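\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lm}[dfn]{Lemma}

\title[Values of nc rational functions in large matrices]{Values of noncommutative rational functions in large matrices and the L'vov--Kaplansky conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A noncommutative rational function can be evaluated in generic $N\times N$ matrices for all large $N$, and so it defines a random matrix model. We describe which matrices this model produces. For every non-constant rational function, the codimension of the set of values is eventually independent of $N$. Generically, this set is cut out by additive relations between the eigenvalues, such as the constancy of the trace or of the determinant. This gives the dimension of the law of the model for absolutely continuous inputs.

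For multilinear polynomials we determine the set of values exactly. Once $N$ is large in terms of the degree, it consists of all traceless matrices if the polynomial is a nonzero sum of commutators, and of all matrices if it is not a sum of commutators. This proves the L'vov--Kaplansky conjecture over $\C$ for all sufficiently large matrices.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu's asymptotic freeness \cite{Voi91} describes the limiting spectral distribution of polynomials in independent random matrices. Inverses are harder to handle, because they need not exist. Mai, Speicher and Yin \cite{MSY19} showed that every noncommutative rational function can be evaluated in sufficiently regular limiting operators. Collins, Mai, Miyagawa, Parraud and Yin \cite{CMMPY} then treated the matrix side. They proved that a non-degenerate rational expression is almost surely defined on absolutely continuous random matrices of large size, and that in the self-adjoint case its spectral distribution converges whenever the inputs converge to such operators. For polynomials in Gaussian matrices, convergence is now also known without self-adjointness \cite{Han26,CKMYZ}.

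These results concern the domain of a rational function $r$ and the limit of a normalized eigenvalue count. They say little about the law of the matrix $r(X^N)$ itself. This law can be singular: an additive commutator has trace $0$, and a multiplicative commutator has determinant $1$. A limiting spectral distribution would not reveal even a large number of hidden relations of this kind. To find them, one has to understand the image of $r$.

The image has a long history in algebra. Shoda \cite{Sho36} proved that every traceless complex matrix is a commutator. Borel \cite{Bor83} proved that every nontrivial group word has Zariski dense image in $SL_N(\C)$. The L'vov--Kaplansky conjecture \cite[Problem 1.98]{Dni} asserts that the values of a multilinear polynomial on $M_N(\C)$ form a vector space. Mesyan \cite{Mes13} conjectured that, for a nonzero multilinear polynomial of degree $m$, they include all traceless matrices when $N\geq m-1$.

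The L'vov--Kaplansky conjecture was proved for $N=2$ by Kanel-Belov, Malev and Rowen \cite{KMR12}, and in degree three by Dykema and Klep \cite{DK16} and Vitas \cite{Vit23}. Vitas \cite{Vit21} also proved an infinite-dimensional version. For arbitrary degree and large $N$, the best estimates known to us bound the codimension of the image by a quantity of order $N$; see the survey \cite{KMRY20}. For general polynomials and rational functions, Bre\v{s}ar and \v{S}emrl \cite{BS23} and Bre\v{s}ar and Vol\v{c}i\v{c} \cite{BV25} obtained Waring-type theorems, which express matrices through several values. In particular, \cite{BV25} shows that a non-constant rational function has a value with $N$ distinct eigenvalues for all large $N$.

This leaves two questions.
\begin{itemize}
\item How many relations can a rational function impose on its values, and what do they look like?
\item Does a multilinear polynomial attain every large matrix that the trace allows?
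\end{itemize}
We answer both.

\begin{thm}\label{thm:main1}
Let $r$ be a non-constant noncommutative rational function over $\C$ in $d$ variables. There is an integer $c=c(r)\geq0$ such that the following holds for all large $N$.
\begin{enumerate}
\item\label{it:codim} The Zariski closure of the image of $r$ has codimension $c$ in $M_N(\C)$.
\item\label{it:laws} There are algebraic functions $\varphi_1,\dots,\varphi_c$ of one variable, possibly depending on $N$, with the following property. For generic $X$, the matrix $r(X)$ has distinct eigenvalues $\lambda_1,\dots,\lambda_N$. The image of a small neighbourhood of $X$ is a neighbourhood of $r(X)$ in the set of matrices whose eigenvalues $\mu_1,\dots,\mu_N$ satisfy the $c$ independent equations
$$\sum_{i=1}^N\int_{\lambda_i}^{\mu_i}\varphi_k(\lambda)\,d\lambda=0,\qquad k=1,\dots,c.$$
Each integral is taken with a suitable branch of $\varphi_k$.
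\item\label{it:random} Suppose that $d=d_1+d_2$ and that $r$ takes self-adjoint values on $M_N(\C)_\sa^{d_1}\times U_N(\C)^{d_2}$. Let $(X^N,U^N)$ have an absolutely continuous law on this manifold. Then the law of $r(X^N,U^N)$ is carried by a semialgebraic set of dimension $N^2-c$, and it is absolutely continuous with respect to Hausdorff measure of that dimension. In particular, it has a density on $M_N(\C)_\sa$ if and only if $c=0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main2}
For every $m$ there is $N_0(m)$ with the following property. Let $p$ be a nonzero complex multilinear polynomial of degree $m$, and let $N\geq N_0(m)$. Then
$$\{p(X):X\in M_N(\C)^m\}=\begin{cases}\mathfrak{sl}_N(\C)&\text{if $p$ is a sum of commutators,}\\ M_N(\C)&\text{otherwise.}\end{cases}$$
\end{thm}

The three parts of Theorem \ref{thm:main1} are proved in Propositions \ref{prop:codim} and \ref{prop:laws} and in Section \ref{subsec:random}. Theorem \ref{thm:main2} is proved in Section \ref{subsec:main}. By the Lefschetz principle, it holds over every algebraically closed field of characteristic zero.

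Theorem \ref{thm:main1} can be read as a version of Borel's theorem for the free field. However complicated $r$ is, it imposes only boundedly many constraints on the $N^2$ entries of its value, and the constraints have the shape of Abel's addition theorem. For example, $c=1$ for each of
$$xy-yx,\qquad xyx^{-1}y^{-1},\qquad (xy-yx)^2,$$
with $\varphi_1(\lambda)=1$, $\lambda^{-1}$ and $\lambda^{-1/2}$, respectively.

Both proofs study the cokernel of the derivative of the evaluation map at well-chosen degenerate tuples. For Theorem \ref{thm:main1} we use block triangular tuples, where second order perturbation theory couples the eigenvalues of the blocks. For Theorem \ref{thm:main2} we use tuples of Weyl (clock and shift) matrices, where the derivative is diagonal. Three ingredients are borrowed. The use of prime sizes to separate eigenvalues appears in \cite{BS23,BV25}. Weyl matrices are classical test matrices for polynomial identities; see \cite{BD02}. Degenerating a conjugacy class to a nilpotent one is standard; see \cite{BK79}.

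We do not settle the L'vov--Kaplansky conjecture for small $N$. We give no explicit value of $N_0(m)$, so Mesyan's threshold is not reached. It would also be interesting to compute $c(r)$ from an expression for $r$.

Section \ref{sec:prelim} collects notation and standard facts. Section \ref{sec:rational} treats rational functions, and Section \ref{sec:multilinear} treats multilinear polynomials. These last two sections are independent of each other.

\section{Preliminaries}\label{sec:prelim}

A property holds for \emph{generic} points of an irreducible variety if it holds on a nonempty Zariski open subset.

\subsection{Noncommutative rational functions and expressions}

We refer to \cite[Section 2]{CMMPY} for the free field. We represent a rational function $r$ by a fixed non-degenerate expression, and we write $\dom_N(r)\subseteq M_N(\C)^d$ for the domain of that expression. It is Zariski open and invariant under simultaneous conjugation. A block triangular tuple lies in the domain if its diagonal blocks do. Theorem \ref{thm:main1} only concerns generic points, so the choice of expression is irrelevant. Adding an unused variable, we may assume that $d\geq2$.

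We use two known facts.
\begin{itemize}
\item[(A)] The set $\dom_N(r)$ is nonempty for all large $N$ \cite[Remark 2.3]{KVV09}. Applied to the inverse of a nonzero rational function, this shows that its generic value is invertible for all large $N$.
\item[(B)] The conjugation-equivariant rational maps $M_N(\C)^d\to M_N(\C)$ form a division algebra of degree $N$, whose centre is the field of invariant rational functions \cite{Pro76}.
\end{itemize}
By (B), the characteristic polynomial of $r(X)$ is a power of a polynomial that is irreducible over the invariant rational functions. That polynomial stays irreducible over the field of all rational functions on $M_N(\C)^d$, because the connected group $GL_N(\C)$ cannot permute its factors nontrivially.

\subsection{Derivatives}\label{subsec:derivatives}

For tuples $X,X'$ in the domain, possibly of different sizes, define a linear map $J_{X,X'}$ by
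$$r\begin{pmatrix}X&B\\0&X'\end{pmatrix}=\begin{pmatrix}r(X)&J_{X,X'}(B)\\0&r(X')\end{pmatrix}.$$
Then $J_X:=J_{X,X}$ is the derivative of $r$ at $X$. The derivative at a direct sum acts blockwise, through the maps $J_{X,X'}$ between the summands. Put
$$\ZZ(X):=\{Z\in M_N(\C):\tr(ZJ_X(H))=0\text{ for all }H\},\qquad c_N:=\min_{X\in\dom_N(r)}\dim\ZZ(X).$$
The minimum is attained generically, and $c_N$ is the codimension of the closure of the image of $r$.

The image of $J_X$ contains every commutator $[H,r(X)]$, so each $Z\in\ZZ(X)$ commutes with $r(X)$. Suppose that $r(X)$ has distinct eigenvalues $\lambda_i$, with spectral idempotents $P_i$. The $\lambda_i$ are holomorphic near $X$, and $d\lambda_i(H)=\tr(P_iJ_X(H))$. Writing $Z=\sum_i z_iP_i$, we identify
\begin{equation}\label{eq:Z}
\ZZ(X)=\Big\{z\in\C^N:\sum_i z_i\,d\lambda_i=0\text{ at }X\Big\}.
\end{equation}

\subsection{Weyl matrices}\label{subsec:weyl}

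Over any field, put $\langle(a,b),(a',b')\rangle:=ba'-ab'$. Let $n$ be an odd prime and $\zeta_n=e^{2\pi i/n}$. For $(a,b)\in\F_n^2$, define a matrix acting on the basis $(e_s)_{s\in\F_n}$ by
$$W_n(a,b)e_s=\zeta_n^{b(2s+a)}e_{s+a}.$$
These matrices form a basis of $M_n(\C)$. We have $\tr W_n(g)=0$ for $g\neq0$, and
\begin{equation}\label{eq:weyl}
W_n(g)W_n(h)=\zeta_n^{\langle g,h\rangle}W_n(g+h).
\end{equation}
For $M\in SL_2(\F_n)$, the map $W_n(g)\mapsto W_n(Mg)$ is an automorphism of $M_n(\C)$, and hence is inner.

\section{Evaluations of noncommutative rational functions}\label{sec:rational}

In this section $r$ is a fixed non-constant rational function. The \emph{spectrum of a tuple} $X$ means the spectrum of $r(X)$.

\subsection{Evaluations in block matrices}

\begin{dfn}
A tuple $X\in\dom_N(r)$, with $N\geq2$, is \emph{regular} if its spectrum is simple and the differentials $d\lambda_i$ at $X$ are pairwise linearly independent.
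\end{dfn}

Regularity is a Zariski open condition.

\begin{lm}\label{lm:regular}
For all large $N$, a generic tuple is regular, and the characteristic polynomial of $r(X)$ is irreducible over the field of rational functions on $M_N(\C)^d$.
\end{lm}

\begin{proof}
If all values of $r$ were scalar, taking direct sums would show that $r$ is constant. So $ry-yr\neq0$ for a new variable $y$. By (A), the generic value of $r$ is not scalar for large $N$. If $N$ is also prime, (B) shows that the characteristic polynomial is irreducible. The eigenvalues are then distinct and non-constant.

Fix two such primes. Every large $N$ is a sum of at least two terms, each equal to one of these primes. Consider a direct sum of generic blocks of these sizes. Its spectrum is simple, and eigenvalues from different blocks have independent differentials. So for all large $N$ the generic spectrum is simple, and some two eigenvalues are algebraically independent. By (B), simplicity of the spectrum implies irreducibility.

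Algebraic dependence is an equivalence relation on the eigenvalues. It is preserved by the Galois group, which acts transitively, so its classes have equal size. There are at least two classes. Hence for large prime $N$ the classes are singletons, and a generic tuple is regular. Taking direct sums once more gives regular tuples of every large size.
\end{proof}

Let $X,X'$ have simple and disjoint spectra $(\lambda_i)$ and $(\lambda'_l)$, with spectral idempotents $P_i$ and $P'_l$. These eigenvalues continue holomorphically to the tuples
$$\begin{pmatrix}X&sB\\tC&X'\end{pmatrix}$$
for small $s,t$. For coefficient vectors $z,z'$ put
$$H_{X,X'}(z,z';B,C):=\partial_s\partial_t\Big(\sum_iz_i\lambda_i+\sum_lz'_l\lambda'_l\Big)\Big|_{s=t=0}.$$
This is bilinear in $(B,C)$, and $H_{X,X'}(z,z';B,C)=H_{X',X}(z',z;C,B)$.

Conjugation by block scalar matrices shows that the eigenvalues depend only on $st$. It also shows that, up to terms of order three, the value of $r$ is
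$$\begin{pmatrix}r(X)+stK&sJ_{X,X'}(B)\\tJ_{X',X}(C)&r(X')+stK'\end{pmatrix},$$
where $K$ and $K'$ are holomorphic in $X,X'$ on the domain of $r$. Second order perturbation theory therefore gives
\begin{equation}\label{eq:H}
H_{X,X'}(z,z';B,C)=\sum_iz_i\tr(P_iK)+\sum_lz'_l\tr(P'_lK')+\sum_{i,l}\frac{z_i-z'_l}{\lambda_i-\lambda'_l}\,G_{il},
\end{equation}
where $G_{il}=\tr\big(P_iJ_{X,X'}(B)P'_lJ_{X',X}(C)\big)$. The function $G_{il}$ is still holomorphic where the two spectra meet. At $X=X'$ we have $G_{ii}=d\lambda_i(B)\,d\lambda_i(C)$.

\begin{lm}\label{lm:triangular}
Let the tuples $X_a$ and $X'_b$ have simple and mutually disjoint spectra, and put
$$\widetilde X=\begin{pmatrix}\bigoplus_aX_a&(B_{ab})\\0&\bigoplus_bX'_b\end{pmatrix}.$$
Under the identification \eqref{eq:Z}, the space $\ZZ(\widetilde X)$ consists of the families $z^a\in\ZZ(X_a)$, $z'^b\in\ZZ(X'_b)$ such that
$$H_{X_a,X'_b}(z^a,z'^b;B_{ab},\,\cdot\,)=0\qquad\text{for all }a,b.$$
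\end{lm}

\begin{proof}
We differentiate the eigenvalues along one block of $\widetilde X$ at a time. Varying a diagonal block only changes its own eigenvalues, and this gives the conditions $z^a\in\ZZ(X_a)$ and $z'^b\in\ZZ(X'_b)$.

Now insert $tC$ in the position opposite to $B_{ab}$. After reordering the blocks, the resulting tuple is block triangular. One diagonal block is $\left(\begin{smallmatrix}X_a&B_{ab}\\tC&X'_b\end{smallmatrix}\right)$, and the other diagonal blocks are unchanged. This gives the displayed condition.

Varying any other block keeps the tuple triangular up to reordering, so it does not change the eigenvalues.
\end{proof}

The next lemma extracts information from the poles in \eqref{eq:H}.

\begin{lm}\label{lm:pole}
Let $X'$ be regular of size $n$, let $z'\in\C^n$, and let $z(X)\in\C^n$ be holomorphic near $X'$. Suppose that $H_{X,X'}(z(X),z';\cdot,\cdot)=0$ for generic $X$ near $X'$. Then, for $X$ close enough to $X'$,
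$$\lambda_i(X)=\lambda_i(X')\quad\Longrightarrow\quad z_i(X)=z'_i.$$
In particular, $z\equiv0$ implies $z'=0$.
\end{lm}

\begin{proof}
Near $X=X'$, the right side of \eqref{eq:H} is a holomorphic function plus
$$\sum_i\frac{z_i(X)-z'_i}{\lambda_i(X)-\lambda_i(X')}\,G_{ii}.$$
By regularity, the denominators vanish on smooth hypersurfaces with distinct tangent spaces at $X'$. Fix $i$, and choose $B,C$ with $G_{ii}\neq0$ at $X'$. Multiply by the $i$-th denominator and evaluate at points of the $i$-th hypersurface that lie on no other. This gives $z_i(X)=z'_i$ on a dense subset of that hypersurface, and hence on all of it.
\end{proof}

Let $X'$ be regular of size $n$. We say that a finite family of pairs $(X_a,B_a)$ \emph{detects} $X'$ if the linear map
$$z'\longmapsto\big(H_{X_a,X'}(0,z';B_a,\,\cdot\,)\big)_a$$
is injective on $\C^n$. By Lemma \ref{lm:pole}, each nonzero $z'$ is sent to a nonzero value by some pair. So at most $n$ pairs suffice to detect $X'$. The $X_a$ can be chosen regular of size $n$, with spectra disjoint from each other and from any prescribed finite set. By the symmetry of $H$, the same holds with the two sides exchanged.

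\subsection{The codimension of the image}

\begin{prop}\label{prop:codim}
The sequence $c_N$ is eventually constant.
\end{prop}

\begin{proof}
Fix a large $n$, a regular $X'$ of size $n$, and a family $(X_a,B_a)$ that detects it. For large $N$, add one more regular block, with corresponding $B$ equal to zero, so that the sizes sum to $N$. Taking the direct sum, we obtain $X\in\dom_N(r)$ and $B$ such that
$$z'\longmapsto H_{X,X'}(0,z';B,\,\cdot\,)$$
is injective. This condition is open in $X$, so we may also assume that $\dim\ZZ(X)=c_N$.

Put $\widetilde X=\left(\begin{smallmatrix}X&B\\0&X'\end{smallmatrix}\right)$. By Lemma \ref{lm:triangular}, the projection $\ZZ(\widetilde X)\to\ZZ(X)$ is injective. Hence $c_{N+n}\leq c_N$.

The same argument applies to $n+1$. So there is $N_1$ such that $c_{N+n}\leq c_N$ and $c_{N+n+1}\leq c_N$ for all $N\geq N_1$. Choose $N_2\geq N_1$ at which $c_N$ takes its least value on $N\geq N_1$. Then $c_N=c_{N_2}$ for all $N\geq N_2+n^2$.
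\end{proof}

We write $c$ for the eventual value. This proves part \eqref{it:codim} of Theorem \ref{thm:main1}.

\begin{prop}\label{prop:laws}
For all large $N$ there are algebraic functions $\varphi_1,\dots,\varphi_c$ such that, for generic $X\in M_N(\C)^d$, the vectors $(\varphi_k(\lambda_i))_{i=1}^N$, taken with suitable branches, form a basis of $\ZZ(X)$.
\end{prop}

\begin{proof}
Fix $N\geq2c+1$ so large that Lemma \ref{lm:regular} applies and $c_{N'}=c$ for all $N'\geq N$.

\emph{Step 1: a minimal configuration.} A \emph{configuration} $\CC$ consists of regular \emph{left blocks} $X_a$ and \emph{right blocks} $X'_b$, all of size $N$ and with mutually disjoint spectra, together with \emph{links} $B_{ab}$. Let $V(\CC)$ be the space $\ZZ(\widetilde X)$ of Lemma \ref{lm:triangular}. Then $\dim V(\CC)\geq c$.

Call $\CC$ \emph{saturated} if its right blocks detect a generic new left block with generic links, and its left blocks detect a generic new right block with generic links. Detection is a Zariski open condition, so it suffices to check it for one new block on each side. Hence saturated configurations exist, and adding blocks preserves saturation. Fix a saturated $\CC$ for which $V:=V(\CC)$ has minimal dimension.

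Add a generic left block $X$, with generic links $L$ to the old right blocks. By saturation, the restriction map from the new space to $V$ is injective. By minimality, it is bijective. So each $v\in V$ extends uniquely by a vector $z_v(X,L)\in\ZZ(X)$. This vector is linear in $v$. As the unique solution of a linear system, it is algebraic and locally holomorphic in $X$. In the same way, a generic right block $X'$ with links $L'$ gives a vector $z'_v(X',L')$.

Now add both blocks, with an \emph{arbitrary} link $B$ between them. The restriction map to $V$ is again injective, and hence bijective. The new components must be $z_v(X,L)$ and $z'_v(X',L')$, which do not depend on $B$. Therefore
\begin{equation}\label{eq:compatible}
H_{X,X'}\big(z_v(X,L),z'_v(X',L');B,C\big)=0\qquad\text{for all }B,C.
\end{equation}

\emph{Step 2: each coordinate depends on one eigenvalue.} Apply Lemma \ref{lm:pole} to \eqref{eq:compatible}. Taking $X=X'$ in its conclusion gives $z_v(X,L)=z'_v(X,L')$. So this vector does not depend on the links, and we call it $z_v(X)$.

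The lemma also shows that the $i$-th coordinate of $z_v$ is locally constant on the level sets of $\lambda_i$. So it equals $\varphi_{v,i}(\lambda_i)$ for an algebraic function $\varphi_{v,i}$. The characteristic polynomial is irreducible, so analytic continuation permutes the indices $i$ transitively. Hence the $\varphi_{v,i}$ are branches of a single algebraic function $\varphi_v$.

For each $i$, the map $v\mapsto\varphi_{v,i}$ is injective. Indeed, if $\varphi_{v,i}=0$, then $z_v\equiv0$. The component $z'^b$ of $v$ on an old right block then satisfies $H_{X,X'_b}(0,z'^b;B,\cdot)=0$ for generic $X$ and $B$. So it vanishes by Lemma \ref{lm:pole}. The components on the old left blocks vanish for the same reason.

\emph{Step 3: the vectors $z_v(X)$ span $\ZZ(X)$.} Let $e=\min(\dim V,c+1)$, and take linearly independent $v_1,\dots,v_e\in V$. Near a generic point, $N-c\geq e$ of the eigenvalues have independent differentials. Say that $\lambda_1,\dots,\lambda_e$ are among them.

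For each $i$, the functions $\varphi_{v_1,i},\dots,\varphi_{v_e,i}$ are linearly independent. Choosing $\lambda_1,\dots,\lambda_e$ one after another, we see that $\det(\varphi_{v_k,i}(\lambda_i))_{k,i\leq e}$ is not identically zero. So $z_{v_1}(X),\dots,z_{v_e}(X)$ are independent for generic $X$. They lie in $\ZZ(X)$, so $e\leq c$. Since $\dim V\geq c$, we get $e=c$, and these vectors form a basis.
\end{proof}

By \eqref{eq:Z}, the functions $\sum_i\int_{\lambda_i}^{\mu_i}\varphi_k$ vanish on the image of a small neighbourhood of a generic $X$. Their differentials on $M_N(\C)$ are independent. By the constant rank theorem, that image is a submanifold of codimension $c$, so it is open in their common zero set. This proves part \eqref{it:laws} of Theorem \ref{thm:main1}.

\subsection{Evaluations in random matrices}\label{subsec:random}

\begin{proof}[Proof of part \eqref{it:random} of Theorem \ref{thm:main1}]
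The manifold $M_N(\C)_\sa^{d_1}\times U_N(\C)^{d_2}$ is connected and real analytic. Each of its tangent spaces is a real form of $M_N(\C)^d$. So it meets every proper algebraic subset of $M_N(\C)^d$ in a null set; compare \cite[Section 3.1]{CMMPY}.

The complexification of the real derivative of $r$ on this manifold is $J_X$. Hence the real derivative has rank at most $N^2-c$ everywhere on the domain, with equality off a null set. The image is semialgebraic, so it has dimension $N^2-c$. Off the null set, $r$ is locally a submersion onto a submanifold of that dimension. Absolute continuity now follows from Fubini's theorem.
\end{proof}

\section{Surjectivity of multilinear polynomials}\label{sec:multilinear}

Throughout this section,
$$p=\sum_{\sigma\in S_m}p_\sigma\,x_{\sigma(1)}\cdots x_{\sigma(m)}\neq0,$$
and $J$ and $\ZZ$ refer to $p$. The polynomial is a sum of commutators exactly when its coefficients sum to zero over each class of cyclically rotated words. We put $\s_N=\mathfrak{sl}_N(\C)$ in that case and $\s_N=M_N(\C)$ otherwise. The values of $p$ form a conjugation-invariant cone in $\s_N$.

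\subsection{Cancellation in Weyl matrices}

For a field $\F$ and $g=(g_1,\dots,g_m)\in(\F^2)^m$, put
$$A_\sigma(g):=\sum_{i<k}\langle g_{\sigma(i)},g_{\sigma(k)}\rangle.$$
For $\F=\F_n$, formula \eqref{eq:weyl} gives
\begin{equation}\label{eq:symbol}
p\big(W_n(g_1),\dots,W_n(g_m)\big)=\Big(\sum_\sigma p_\sigma\zeta_n^{A_\sigma(g)}\Big)W_n(g_1+\dots+g_m).
\end{equation}

\begin{dfn}
The tuple $g\in(\F^2)^m$ is \emph{null} if $\sum_{\sigma:A_\sigma(g)=a}p_\sigma=0$ for every $a\in\F$. For $\delta\in\F^2$, we write $g[j,\delta]$ for the tuple obtained by changing $g_j$ so that the sum of all entries becomes $\delta$.
\end{dfn}

We first work over $\C$. For a skew-symmetric $m\times m$ matrix $\alpha$, put
$$Q_\alpha(g):=\sum_{i<k}\alpha_{ik}\langle g_i,g_k\rangle.$$
The map $\alpha\mapsto Q_\alpha$ is linear and injective. If $\alpha\neq0$, then $Q_\alpha$ is a quadratic form of rank at least $4$, and so it is irreducible. We have $A_\sigma=Q_{\varepsilon^\sigma}$, where $\varepsilon^\sigma_{ik}$ is $1$ or $-1$ according as $x_i$ precedes or follows $x_k$ in the word $\sigma$.

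A generic $g$ is not null, because the forms $A_\sigma$ are distinct. The null tuples form a finite union of varieties defined by equations $A_\sigma=A_\tau$. So each hypersurface component of this set is a quadric $\{Q_\alpha=0\}$, where $\alpha=(\varepsilon^\sigma-\varepsilon^\tau)/2$ has entries in $\{0,\pm1\}$. We call such an $\alpha$ a \emph{wall}. It is determined by the quadric up to sign.

Let $\supp\alpha$ be the set of pairs $\{i,k\}$ with $\alpha_{ik}\neq0$. Let $S(\alpha)$ be the set of indices $j$ whose row $\alpha_j$ is nonzero.

\begin{lm}\label{lm:walls}
If $\alpha$ and $\beta$ are walls and $\beta\neq\pm\alpha$, then $\supp\alpha\cap\supp\beta=\emptyset$.
\end{lm}

\begin{proof}
Take any $\sigma$ with $p_\sigma\neq0$. At a generic point of $\{Q_\alpha=0\}$, the term $\sigma$ must cancel. So there is $\tau$ with $p_\tau\neq0$ and $\varepsilon^\sigma-\varepsilon^\tau=\pm2\alpha$. Thus $\varepsilon^\sigma$ agrees with $\alpha$ or with $-\alpha$ on $\supp\alpha$, and $\varepsilon^\tau$ differs from $\varepsilon^\sigma$ exactly on $\supp\alpha$.

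By the same reasoning, each of $\varepsilon^\sigma$ and $\varepsilon^\tau$ agrees with $\beta$ or with $-\beta$ on $\supp\beta$. If the two supports share a pair, these two signs are opposite, and so $\supp\beta\subseteq\supp\alpha$. By symmetry the supports are equal. Comparing with $\varepsilon^\sigma$ gives $\beta=\pm\alpha$.
\end{proof}

The next proposition is the key step. It will provide a zero of $p$ at which the cokernel of the derivative has dimension at most $n+O(1)$.

\begin{prop}\label{prop:line}
After renumbering the variables, there are $g\in(\Z^2)^m$ and a set of indices $S\ni1$ with the following properties.
\begin{enumerate}
\item\label{it:null} Either $g$ is null or $S=\{1\}$.
\item\label{it:line} The set $\Delta=\{\delta\in\C^2:g[j,\delta]\text{ is null for all }j\in S\}$ contains at most one affine line.
\item\label{it:distinct} The numbers $A_\sigma(0,g_2,\dots,g_m)$ are different for different orderings of $x_2,\dots,x_m$.
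\end{enumerate}
\end{prop}

\begin{proof}
Fix an index $j$ and generic $(g_i)_{i\neq j}$. Components of codimension at least two contribute only finitely many values of $g_j$ for which $g$ is null. Hence
\begin{itemize}
\item[$(*)$] every line of such values has the form $\{g_j:Q_\beta(g)=0\}$ for a wall $\beta$ with $\beta_j\neq0$.
\end{itemize}
If there are no walls, we take $S=\{1\}$ and a generic integer tuple $g$.

Otherwise, choose a wall $\alpha$ for which $|S(\alpha)|$ is maximal. Put $S=S(\alpha)$, and renumber so that $1\in S$. For a row vector $\rho$, write $\rho\cdot g=\sum_k\rho_kg_k$. Adding $\gamma$ to $g_j$ changes $Q_\beta(g)$ into
$$Q_\beta(g)+\langle\gamma,\beta_j\cdot g\rangle.$$
So for each $j\in S$, forgetting $g_j$ is a dominant map from the quadric $\{Q_\alpha=0\}$. Integer points are Zariski dense in the quadric, since its equation can be solved for one coordinate.

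Let $g$ be a generic integer point of the quadric. Then \eqref{it:null} and \eqref{it:distinct} hold, and $(*)$ holds for every $j\in S$. We also require that each of the finitely many linear or quadratic forms below vanishes at $g$ only if it vanishes on the whole quadric.

It remains to prove \eqref{it:line}. Use the coordinate $\gamma=\delta-\sum_ig_i$, and let $\ell$ be a line in $\Delta$. By $(*)$, for each $j\in S$ there is a wall $\beta^j$, whose $j$-th row $\rho^j$ is nonzero, such that
\begin{equation}\label{eq:ell}
\ell=\{\gamma:Q_{\beta^j}(g)+\langle\gamma,\rho^j\cdot g\rangle=0\}.
\end{equation}
If $0\in\ell$, then $Q_{\beta^1}(g)=0$, and so $\beta^1=\pm\alpha$. This determines $\ell$. We now assume that $0\notin\ell$ and derive a contradiction.

In this case no $\beta^j$ equals $\pm\alpha$. Let $j,k\in S$. By \eqref{eq:ell}, the vectors $\rho^j\cdot g$ and $\rho^k\cdot g$ are parallel. Thus $Q_\eta(g)=0$ for the skew-symmetric matrix
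$$\eta_{il}=\rho^j_i\rho^k_l-\rho^k_i\rho^j_l,$$
and so $\eta$ is a multiple of $\alpha$. Since $\rho^j_j=0$, the $j$-th row of $\eta$ is a multiple of $\rho^j$. If $\eta$ were nonzero, the nonzero rows $\alpha_j$ and $\rho^j$ would be proportional. This is impossible by Lemma \ref{lm:walls}. Hence $\eta=0$, and $\rho^j=\pm\rho^k$.

Changing the signs of the walls, we may assume that all $\rho^j$ equal one vector $\rho$. Then \eqref{eq:ell} gives $Q_{\beta^j}(g)=Q_{\beta^k}(g)$, so $\beta^j-\beta^k$ is a multiple of $\alpha$. Its support is disjoint from $\supp\alpha$, so it is zero.

We have found a single wall $\beta$ whose $j$-th row equals $\rho$ for all $j\in S$. As $\beta$ has zero diagonal, $\rho$ vanishes on $S$. So $S(\beta)$ contains $S$ and also the nonempty support of $\rho$, which is disjoint from $S$. This contradicts the maximality of $|S(\alpha)|$.
\end{proof}

\subsection{Zeros with a small cokernel}

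\begin{dfn}
A subspace $\mathcal Y\subseteq M_n(\C)$ is \emph{separated} if there are nonzero $u,v\in\C^n$ such that $v^TZu=0$ for all $Z\in\mathcal Y$, and $Z=0$ is the only element of $\mathcal Y$ with $Zu=0$ and $v^TZ=0$.
\end{dfn}

Subspaces of a separated space are separated. The property is preserved under left and right multiplication by invertible matrices.

\begin{lm}\label{lm:separated}
Let $C\geq1$, and let $n>2C(C+1)^2$ be prime. Let $\Gamma\subseteq\F_n^2$ be the union of an affine line and at most $C$ further points. Then the span of $\{W_n(\delta):\delta\in\Gamma\}$ is separated.
\end{lm}

\begin{proof}
After conjugating and multiplying by a Weyl matrix, we may assume that the line is $\{0\}\times\F_n$. Its Weyl matrices span the diagonal matrices. Let $F$ be the set of remaining points, and let $D$ consist of $0$ and their first coordinates.

Choose $h\in\F_n$ such that $jh\notin D-D$ for $1\leq j\leq2C$. The bound on $n$ allows this. Put $T=\{0,h,\dots,(2C-1)h\}$. The translates $T+a$, for $a\in D$, are pairwise disjoint. Let $u$ be the indicator vector of $T$.

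For $z\in\C^F$, the vector $w_z=\sum_{\delta\in F}z_\delta W_n(\delta)u$ vanishes on $T$. Its coordinate at $jh+a$, for $0\leq j<2C$ and $a\in D\setminus\{0\}$, is
$$\sum_{b:(a,b)\in F}z_{(a,b)}\,\zeta_n^{ab}\,(\zeta_n^{2bh})^j.$$
The numbers $\zeta_n^{2bh}$ are distinct, and there are at most $C$ of them. By Vandermonde's determinant, if some $z_{(a,b)}$ is nonzero, this sum cannot vanish for $C$ consecutive values of $j$. So $w_z$ has at least two nonzero coordinates whenever $z\neq0$.

In particular, the space of all $w_z$ contains no coordinate vector. Hence there is a vector $v$, whose support is exactly the complement of $T$, such that $v^Tw_z=0$ for all $z$.

Let $Z=Z_0+\sum_{\delta\in F}z_\delta W_n(\delta)$ with $Z_0$ diagonal. Then $v^TZu=0$. If $Zu=0$, the coordinates outside $T$ give $z=0$, and those in $T$ show that $Z_0$ vanishes on $T$. If also $v^TZ=0$, then $Z_0$ vanishes outside $T$ as well.
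\end{proof}

For $t\in\C^m$ we write $tX=(t_1X_1,\dots,t_mX_m)$. By multilinearity, $\im J_{tX}=\im J_X$ if no $t_j$ is zero.

\begin{prop}\label{prop:seeds}
There are distinct primes $n,n'$ and tuples $X\in M_n(\C)^m$, $X'\in M_{n'}(\C)^m$ such that the following holds for all $Y,Y'\in\{X,X'\}$.
\begin{enumerate}
\item\label{it:s1} We have $p(Y)=0$, and $\ZZ(Y)+\C I$ is separated.
\item\label{it:s2} If $p$ is not a sum of commutators, then the identity matrix of the size of $Y$ is a value of $p$ and lies in $\im J_Y$.
\item\label{it:s3} The map $J_{tY,t'Y'}$ is surjective for generic $t,t'\in\C^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $g$ and $S$ from Proposition \ref{prop:line}. For a large prime $n$, put $X_j=W_n(g_j)$, except that $X_1=0$ if $g$ is not null. Then $p(X)=0$ by \eqref{eq:symbol}.

The field $K$ generated by the coefficients $p_\sigma$ is finitely generated. So the algebraic closure of $\Q$ in $K$ is a number field. For every prime $n$ unramified in that field, the $n$-th cyclotomic polynomial is irreducible over $K$. If also $n>m!$, the scalar in \eqref{eq:symbol} vanishes only when the tuple is null over $\F_n$.

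Let $\Delta_n$ be the set of $\delta\in\F_n^2$ such that $g[j,\delta]$ is null over $\F_n$ for all $j\in S$. Suppose that $\delta\notin\Delta_n$, and choose $j\in S$ for which $g[j,\delta]$ is not null. Varying $X_j$ in the direction of the appropriate Weyl matrix shows that $W_n(\delta)\in\im J_X$. Hence
$$\ZZ(X)\subseteq\operatorname{span}\{W_n(-\delta):\delta\in\Delta_n\}.$$

A tuple is null exactly when $S_m$ can be partitioned into classes with coefficient sum zero, on each of which $A_\sigma$ is constant. Also, $A_\sigma(g[j,\delta])$ is an affine function of $\delta$ with integer coefficients. So $\Delta$ and $\Delta_n$ are the unions of the solution sets of the same finite list of integer linear systems, solved over $\C$ and over $\F_n$.

For large $n$, reduction modulo $n$ preserves the ranks of the coefficient matrices and augmented matrices of these systems and of their pairwise combinations. So $\Delta_n$ lies in the union of one affine line and a set whose size is bounded independently of $n$. We add the point $0$ and apply Lemma \ref{lm:separated}. This proves \eqref{it:s1}.

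For \eqref{it:s2}, consider the tuple $g[1,0]$. Its entries sum to zero, so $A_\sigma(g[1,0])$ is unchanged when the word $\sigma$ is rotated. When $x_1$ comes first, it equals $A_\sigma(0,g_2,\dots,g_m)$. By Proposition \ref{prop:line}\eqref{it:distinct}, different cyclic classes therefore give different values, and they remain different modulo large $n$. If $p$ is not a sum of commutators, it follows that $g[1,0]$ is not null over $\F_n$. By \eqref{eq:symbol}, we get $p(H,X_2,\dots,X_m)=I$ for some $H$. This matrix is a value of $p$, and it lies in $\im J_X$.

For \eqref{it:s3}, let $Y,Y'$ be the tuples constructed for two primes $q,q'$, which may be equal. We only vary $x_1$. Group the words according to the set $P\subseteq\{2,\dots,m\}$ of variables that precede $x_1$, and let $P^c$ be its complement in $\{2,\dots,m\}$. The corresponding part of $J_{tY,t'Y'}$ is
\begin{equation}\label{eq:offdiag}
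H\longmapsto\sum_P\Big(\prod_{j\in P}t_j\prod_{j\in P^c}t'_j\Big)\,\kappa_P(\zeta_q,\zeta_{q'})\;W_q\Big(\sum_{j\in P}g_j\Big)\,H\,W_{q'}\Big(\sum_{j\in P^c}g_j\Big).
\end{equation}
Here $\kappa_P(y,y')=\sum p_\sigma y^{a_\sigma}y'^{\,a'_\sigma}$, summed over the words with this $P$. The integers $a_\sigma$ and $a'_\sigma$ are the sums $\sum\langle g_i,g_k\rangle$ over the pairs in which $x_i$ precedes $x_k$, within the prefix and the suffix respectively.

For fixed $P$, the sum $a_\sigma+a'_\sigma$ differs from $A_\sigma(0,g_2,\dots,g_m)$ by a constant. These sums are therefore distinct, and the Laurent polynomial $\kappa_P(y,y)$ is nonzero for some $P$. Fix such a $P$. Choose a large prime $n$ with $\kappa_P(\zeta_n,\zeta_n)\neq0$. Then choose a large prime $n'\neq n$ such that $\kappa_P$ is also nonzero at $(\zeta_n,\zeta_{n'})$, $(\zeta_{n'},\zeta_n)$ and $(\zeta_{n'},\zeta_{n'})$. Each condition excludes finitely many primes.

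Take $t$ and $t'$ to be the indicator vectors of $P$ and $P^c$. Only the term $P$ survives in \eqref{eq:offdiag}, and it is invertible. So \eqref{eq:offdiag} is invertible for generic $t,t'$.
\end{proof}

\subsection{Main result}\label{subsec:main}

We now prove Theorem \ref{thm:main2}. The plan is to form a direct sum of the tuples just constructed. At this zero of $p$, the image of the derivative meets the conjugacy class of rank one nilpotent matrices transversally. Every non-scalar matrix can be conjugated and rescaled to lie close to that class, so homogeneity finishes the proof.

\begin{lm}\label{lm:cone}
Let $Y\in M_N(\C)^m$ satisfy $p(Y)=0$. Suppose that $\im J_Y$ contains a nilpotent matrix $E$ of rank one such that
$$\im J_Y+[M_N(\C),E]=\s_N.$$
Then every non-scalar matrix in $\s_N$ is a value of $p$.
\end{lm}

\begin{proof}
Write $E=J_Y(B_0)$. For $B\in M_N(\C)^m$ and $G\in GL_N(\C)$, put
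$$f_\varepsilon(B,G):=\varepsilon^{-1}\,G\,p(Y+\varepsilon B)\,G^{-1}\in\s_N.$$
Since $p(Y)=0$, this is a polynomial in $\varepsilon$, and $f_0(B,G)=GJ_Y(B)G^{-1}$. We have $f_0(B_0,I)=E$, and by hypothesis $f_0$ is a submersion at $(B_0,I)$.

By the implicit function theorem, the image of $f_\varepsilon$ contains a neighbourhood of $E$ in $\s_N$ for small $\varepsilon\neq0$. All these matrices are values of $p$. Conjugating, we see that the values of $p$ contain a neighbourhood in $\s_N$ of the matrix unit $e_{1N}$.

Let $A\in\s_N$ be non-scalar. After conjugation we may assume that $A_{1N}\neq0$. With $G_s=\operatorname{diag}(s,1,\dots,1,s^{-1})$,
$$\frac{1}{s^2A_{1N}}\,G_sAG_s^{-1}\longrightarrow e_{1N}\qquad(s\to\infty).$$
So a nonzero multiple of a conjugate of $A$ is a value of $p$. Hence $A$ is a value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $n,n',X,X'$ be as in Proposition \ref{prop:seeds}, and let $N\geq nn'$. Write $N$ as a sum of terms equal to $n$ or $n'$. Form the corresponding direct sum $Y=\bigoplus_aY_a$, where each $Y_a$ is $t^aX$ or $t^aX'$ with generic $t^a\in\C^m$. Then $p(Y)=0$. By Proposition \ref{prop:seeds}\eqref{it:s3}, the map $J_Y$ is surjective on every off-diagonal block. Hence
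$$\ZZ(Y)=\bigoplus_a\ZZ(Y_a).$$

Let $u_a,v_a$ be vectors showing that $\ZZ(Y_a)+\C I$ is separated. Put $u=(u_a)$, $v=(v_a)$ and $E=uv^T$. Since $v_a^Tu_a=0$ for all $a$, the matrix $E$ is nilpotent of rank one. For $Z=\bigoplus_aZ_a\in\ZZ(Y)$ we have $\tr(ZE)=\sum_av_a^TZ_au_a=0$. Thus $E\in\im J_Y$.

The annihilator of $\im J_Y+[M_N(\C),E]$ under the trace pairing consists of the $Z\in\ZZ(Y)$ that commute with $E$. Such a $Z$ satisfies $Zu=\lambda u$ and $v^TZ=\lambda v^T$ for one scalar $\lambda$. Applying separation to each $Z_a-\lambda I$ gives $Z=\lambda I$.

If $p$ is a sum of commutators, the annihilator is therefore exactly $\C I$. Otherwise $I\in\im J_Y$ by Proposition \ref{prop:seeds}\eqref{it:s2}, which forces $\lambda=0$. In both cases the hypothesis of Lemma \ref{lm:cone} holds, so every non-scalar matrix in $\s_N$ is a value of $p$.

The zero matrix is a value. If $p$ is not a sum of commutators, then all scalar matrices are values, by Proposition \ref{prop:seeds}\eqref{it:s2} and direct sums. So the image of $p$ is $\s_N$ for every $N\geq nn'$.

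It remains to make the threshold independent of $p$. For each pair of distinct primes $(n,n')$, consider the set of $p\in\C^{m!}\setminus\{0\}$ for which tuples as in Proposition \ref{prop:seeds} exist. It is defined by finitely many polynomial conditions and quantifiers, so it is constructible. These countably many sets cover $\C^{m!}\setminus\{0\}$.

An irreducible complex variety is not a countable union of proper closed subsets. By induction on the dimension, every countable constructible cover of a complex variety therefore has a finite subcover. We take $N_0(m)$ to be the largest product $nn'$ that occurs in such a subcover.
\end{proof}

\end{document}
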